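\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shI}{\mathcal{I}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shR}{\mathcal{R}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\one}{\mathbf{1}}
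\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Varieties with trivial canonical class]
{Simply connected varieties with trivial canonical class beyond the
Beauville--Bogomolov classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14J32, 14J42, 14G17, 14M15}

\begin{abstract}
For every power $q\geq 3$ of a prime $p$ and every $r\geq 2$, we construct
simply connected smooth projective varieties $Y$ in characteristic $p$ with
trivial canonical class, second Betti number one, and
$H^*(Y,\O_Y)=k[x]/(x^{r+1})$, where $x$ has degree $q-1$.
They are not Calabi--Yau, not symplectic, and not products, and they do not
lift to characteristic zero. For $q\geq 4$ the versal deformation ring over
the Witt vectors is a power series ring over $k$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By the Beauville--Bogomolov Theorem \cite{Beauville}, simply connected complex
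projective manifolds with trivial canonical class are products of two kinds
of building blocks. The algebra $H^*(Y,\O_Y)$ tells them apart. In both cases
it has the form
$$
\CC[x]/(x^{r+1}),\qquad \deg(x)=m,
$$
with $r=1$ for Calabi--Yau manifolds and $m=2$ for hyperk\"ahler manifolds.
No other pair $(r,m)$ occurs for such manifolds. Krug \cite{Krug} calls a
structure sheaf with this cohomology a \emph{$\PP^r[m]$-unit}, and found
examples with $m=4$ among free quotients of products.

What are the building blocks in characteristic $p>0$?
It is well known that Calabi--Yau varieties need not come from characteristic
zero. Hirokado \cite{Hirokado} and Schr\"oer \cite{Schroeer} found
nonliftable projective threefolds for $p\leq 3$, and Burek, Chmiel, Cynk and
Oczko \cite{BCCO} recently found one for $p=5$. Achinger and Zdanowicz \cite{AZ}
gave examples of dimension $2p$ for all $p\geq 5$. These varieties still have
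the coherent cohomology of the first classical series.
In the positive direction, Patakfalvi and Zdanowicz \cite{PZ} proved a weak
decomposition theorem for Frobenius split varieties.

Some varieties with trivial canonical class outside the classical list are
also known. R\"ossler and Schr\"oer \cite{RS} obtained them from Moret-Bailly
families; these have infinite fundamental group. Srivastava
\cite{Srivastava} observed that Hilbert schemes of supersingular Enriques
surfaces are simply connected examples; these exist only for $p=2$ and have
$H^1(\O)\neq 0$. The goal of this paper is to show that in every positive
characteristic there are infinitely many further series of simply connected
building blocks.

\begin{maintheorem}
Let $k$ be an algebraically closed field of characteristic $p>0$, let
$q\geq 3$ be a power of $p$, and let $r\geq 2$. There is a smooth projective
variety $Y$ over $k$ of dimension $r(q-1)$ with the following properties.
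\begin{enumerate}
\item We have $\omega_Y=\O_Y$, $\pi_1(Y)=0$ and $b_2(Y)=1$, and $Y$ carries no
nondegenerate $2$-form.
\item We have $H^*(Y,\O_Y)=k[x]/(x^{r+1})$ as graded algebras, with
$\deg(x)=q-1$.
\item The variety $Y$ has no formal lifting to characteristic zero.
\item For $q\geq 4$, the versal deformation ring of $Y$ over the Witt vectors
is $k[[t_1,\ldots,t_N]]$ for some $N>0$.
\end{enumerate}
\end{maintheorem}

For $q\geq 4$, no simply connected complex projective manifold with trivial
canonical class has the algebra in (2). For $q=3$ we get, in every even
dimension $2r\geq 4$, varieties that have the algebra $H^*(\O)$ of a
hyperk\"ahler manifold without being symplectic. This too is impossible over
$\CC$. Part (4) bears on Schr\"oer's question \cite{Schroeer} how obstructions
over $k$ relate to obstructions over the Witt vectors: Here there are moduli
and no obstructions over $k$, whereas $p$ vanishes on the base of every
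deformation. Note that the dimension grows with $p$. So the theorem does not
decide the question of van der Geer and Katsura \cite{GK} whether Calabi--Yau
varieties of fixed dimension lift in all large characteristics.

Our varieties are zero schemes of sections of $F^*(\shS^\vee)\otimes\O(1)$ on
the Grassmannian $\Gr(r,r+q)$, where $\shS$ is the tautological bundle and $F$
is the $q$-th power Frobenius. The closest earlier construction is due to Cheng
\cite{Cheng}. He showed that certain Fano schemes of linear spaces on Fermat
hypersurfaces of degree $q+1$ are simply connected with trivial canonical
class, and proposed their further study. Our method computes the cohomology of
their structure sheaves as well (Remark \ref{cheng}). The main difficulty is
that Bott's Theorem fails in characteristic $p$. We replace it by two linear
inequalities that hold for every line bundle with nonzero cohomology.

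Here is the plan. Section 1 contains the construction and the topological
invariants. In Section 2 we prove the two inequalities, and in Section 3 we
use them to determine $H^*(Y,\O_Y)$. Section 4 deduces nonliftability from
Hodge theory. In Section 5 we compute the versal deformation ring. The last
section shows that all Artin--Mazur formal groups of $Y$ are additive.

\section{Zero schemes and their invariants}
\label{invariants}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$,
$q\geq 3$ is a power of $p$, and $r\geq 2$. Set
$$
n=r+q,\qquad m=q-1,\qquad d=rm.
$$
Let $V$ be a vector space of dimension $n$, and $G=\Gr(r,V)$ the Grassmannian
of $r$-dimensional subspaces, with tautological sequence
$0\ra\shS\ra V\otimes\O_G\ra\shQ\ra 0$.
Write $\O_G(1)=\det\shS^\vee$ and $h=c_1(\O_G(1))$. We have $\dim G=rq$,
$\Theta_G=\shS^\vee\otimes\shQ$ and $\omega_G=\O_G(-n)$.
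Let $F:G\ra G$ be the absolute $q$-th power Frobenius, and put
$$
\shE=F^*(\shS^\vee)\otimes\O_G(1).
$$
This bundle has rank $r$ and determinant $\O_G(q+r)=\omega_G^\vee$. Its top
Chern class
\begin{equation}
\label{class}
c_r(\shE)=h^r+\sum_{i=1}^r q^i\,c_i(\shS^\vee)\,h^{r-i}
\end{equation}
is the sum of $h^r$ and a nonnegative combination of Schubert classes.

\begin{proposition}
\label{existence}
A general section $s\in H^0(G,\shE)$ is transversal to the zero section. The
zero scheme $Y$ of any transversal section is smooth of dimension $d$, with
$\omega_Y=\O_Y$.
\end{proposition}

\proof
The bundle $F^*(\shS^\vee)$ is globally generated and $\O_G(1)$ is very ample.
Hence $H^0(G,\shE)$ surjects onto $\shE/\mathfrak{m}_z^2\shE$ for each closed
point $z\in G$. So the sections that vanish at $z$ with nonsurjective
derivative have codimension $r+(rq-r+1)$, which exceeds $\dim G$. This gives
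the first assertion. The zero scheme is nonempty by (\ref{class}), and
adjunction gives $\omega_Y=\O_Y$.
\qed

\medskip
For the rest of the paper, $Y\subset G$ is the zero scheme of an arbitrary
transversal section $s$. Let $l\neq p$ be a prime. The next proof is the usual
one for Sommese's Lefschetz Theorem (\cite{Lazarsfeld}, Section 7.1).

\begin{proposition}
\label{lefschetz}
The restriction map $H^i(G,\QQ_l)\ra H^i(Y,\QQ_l)$ is bijective for $i<d$ and
injective for $i=d$. In particular, $Y$ is connected and $b_2(Y)=1$.
\end{proposition}

\proof
Let $P\ra G$ be the bundle of lines in $\shE^\vee$. Since $\shE^\vee$ is a
subbundle of $\O_G(-1)^{\oplus n}$, we have $P\subset G\times\PP^{n-1}$, and
$\O_P(1)$ is the restriction of the ample sheaf $\O(1,1)$. The section $s$
defines a section of $\O_P(1)$. Its nonvanishing locus is affine of dimension
$rq+r-1$, and is a bundle of affine spaces over $G-Y$. By Artin's Vanishing
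Theorem, $H^i(G-Y,\QQ_l)=0$ for $i\geq rq+r$. Poincar\'e duality gives
$H^i_c(G-Y,\QQ_l)=0$ for $i\leq d$. The statement follows, because $d\geq 4$.
\qed

\begin{proposition}
\label{fundamental}
The algebraic fundamental group of $Y$ is trivial.
\end{proposition}

\proof
We use Debarre's criterion (\cite{Debarre}, Corollaire 7.4), which holds in
every characteristic: An irreducible closed subvariety $Y\subset G$ with
$[Y]\cdot[Y]\cdot\sigma\neq 0$ is algebraically simply connected. Here $\sigma$
is the class of $\Gr(r,V')$ for a hyperplane $V'\subset V$.
This subvariety has dimension $r(q-1)\geq 2r$, so $h^{2r}\sigma\neq 0$.
Products of Schubert classes are nonnegative combinations of Schubert classes.
Hence (\ref{class}) gives $c_r(\shE)^2\sigma\neq 0$.
\qed

\medskip
In particular $Y$ is not a product. Nor does it become one after passing to a
connected torsor under a finite group scheme: Such a torsor is universally
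homeomorphic to $Y$, and still has $b_2=1$.

\begin{proposition}
\label{chern}
The class $c_3(Y)\in H^6(Y,\QQ_l)$ is nonzero. Hence $Y$ carries no
nondegenerate $2$-form.
\end{proposition}

\proof
Let $z_1,\ldots,z_r$ be the Chern roots of $\shS^\vee$. In the Grothendieck
group, $\Theta_Y$ is the restriction of
$n\shS^\vee-\shS^\vee\otimes\shS-\shE$. Since $c_1(Y)=0$, we get
$$
3c_3(Y)=6\operatorname{ch}_3(\Theta_Y)
=n\sum_a z_a^3-\sum_a(qz_a+z_1+\ldots+z_r)^3.
$$
This symmetric polynomial takes the value $(q+1)-(q+1)^3\neq 0$ at
$(1,0,\ldots,0)$. Since $q\geq 3$, the symmetric polynomials of degree three
inject into $H^6(G,\QQ_l)$. So Proposition \ref{lefschetz} settles the case
$d\geq 6$. The only other case is $q=3$, $r=2$. Then the polynomial is
$-60(z_1^3+z_1^2z_2+z_1z_2^2+z_2^3)=-60c_3(\shQ)$, and
$c_3(\shQ)\cdot h\cdot[Y]>0$ by (\ref{class}). Finally, an isomorphism
$\Theta_Y\simeq\Omega^1_Y$ would give $c_3(Y)=-c_3(Y)$.
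\qed

\section{Line bundles on flag varieties}
\label{flags}

In this section it plays no role that $q=n-r$ is a power of $p$.
For $0\leq b\leq r$, let $\Fl_b$ be the variety of flags
$S_1\subset\ldots\subset S_b\subset V$ with $\dim S_a=a$. It carries the line
bundles $\shL_a=\shS_a/\shS_{a-1}$. For $\mu\in\ZZ^b$ and
$J\subset\{1,\ldots,b\}$ we write
$$
\shL^\mu=\shL_1^{\otimes\mu_1}\otimes\ldots\otimes\shL_b^{\otimes\mu_b}
\qquad\text{and}\qquad \mu(J)=\sum_{a\in J}\mu_a.
$$
Let $J^c$ be the complement of $J$. We denote by $\one_J$ the characteristic
vector of $J$, by $\one_a$ that of $\{a\}$, and set $\one=(1,\ldots,1)$. A
sheaf is called \emph{acyclic} if all its cohomology groups, including $H^0$,
vanish.

The variety $\Fl=\Fl_r$ is the bundle of complete flags in $\shS$. Pulling a
vector bundle back from $G$ to $\Fl$ does not change its cohomology, and we
omit such pullbacks from the notation. For $J\subset\{1,\ldots,r\}$, let
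$e(J)$ be the number of pairs $a<b$ with $a\in J$ and $b\notin J$. Thus
$e(J)=0$ means that $J$ consists of the last $|J|$ indices.

\begin{proposition}
\label{inequalities}
Suppose that the line bundle $\shL^\mu$ on $\Fl$ is not acyclic. Then there is
a subset $J\subset\{1,\ldots,r\}$, say with $i$ elements, such that
$$
\mu(J)\geq i(q+i)+e(J)\qquad\text{and}\qquad \mu(J^c)\leq i(r-i)-e(J).
$$
\end{proposition}

\proof
We prove the following by induction on $b$: If $\shL^\mu$ is not acyclic on
$\Fl_b$, then some $J\subset\{1,\ldots,b\}$ satisfies
\begin{equation}
\label{induction}
\mu(J)\geq\binom{|J|}{2}+\sum_{a\in J}(n-a+1),\qquad
\mu(J^c)\leq\#\{(a,a')\in J^c\times J\mid a<a'\}.
\end{equation}
For $b=r$ this is the assertion, because
$\sum_{a\in J}(r-a)=\binom{i}{2}+e(J)$. For $b=0$ there is nothing to prove.

The projection $f:\Fl_b\ra\Fl_{b-1}$ is the bundle of lines in
$\shR=V/\shS_{b-1}$, which has rank $\rho=n-b+1$, and $\shL_b$ is its
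tautological line bundle. Write $\mu=(\mu',c)$. Then
$$
Rf_*(\shL_b^{\otimes c})=
\begin{cases}
\Sym^{-c}(\shR^\vee) & \text{if } c\leq 0,\\
0 & \text{if } 0<c<\rho,\\
\Sym^{c-\rho}(\shR^\vee)^\vee\otimes\shL^{-\one}[1-\rho] & \text{if } c\geq\rho,
\end{cases}
$$
where we used $\det\shR=\shL^{-\one}$. The trivial bundle
$\Sym^t(V^\vee)\otimes\O$ has a filtration with quotients
$\Sym^{t-u}(\shR^\vee)\otimes\Sym^u(\shS_{b-1}^\vee)$, $0\leq u\leq t$.
By induction on $t$, the bundle $\Sym^t(\shR^\vee)$ therefore lies in the
triangulated category generated by those $\shL^{-\nu}$ for which
$\nu\in\ZZ^{b-1}$ has nonnegative entries with sum $|\nu|\leq t$.

Suppose $c\leq 0$. Then some $\shL^{\mu'-\nu}$ with $\nu\geq 0$ and
$|\nu|\leq -c$ is not acyclic. The induction hypothesis gives a partition
$\{1,\ldots,b-1\}=J'\cup K$ such that $J'$ satisfies (\ref{induction}) for
$\mu'-\nu$. Then $J=J'$ works for $\mu$, since
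$$
\mu(J)\geq(\mu'-\nu)(J')\qquad\text{and}\qquad
\mu(J^c)=\mu'(K)+c\leq(\mu'-\nu)(K).
$$

Now suppose $c\geq\rho$. Then some $\shL^{\lambda}$ with
$\lambda=\mu'+\nu-\one$, $\nu\geq 0$ and $|\nu|\leq c-\rho$ is not acyclic.
Choose a partition $J'\cup K$ for $\lambda$ as before, and set
$J=J'\cup\{b\}$. We have
$$
\mu(J)\geq\lambda(J')+|J'|+\rho\qquad\text{and}\qquad
\mu(J^c)\leq\lambda(K)+|K|.
$$
In passing from $J'$ to $J$, the right hand sides of (\ref{induction}) increase
by exactly $|J'|+\rho$ and $|K|$. So $J$ works for $\mu$.
\qed

\medskip
For the weights that concern us, these inequalities leave almost no room:

\begin{corollary}
\label{extremal}
Let $0\leq j\leq r$. Suppose that the entries of $\mu\in\ZZ^r$ are at most
$q+j$ and have sum $j(r+q)$. If $\shL^\mu$ is not acyclic, then the last $j$
entries of $\mu$ equal $q+j$. In any case $H^t(\Fl,\shL^\mu)=0$ for $t<jq$.
\end{corollary}

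\proof
We may assume that $\shL^\mu$ is not acyclic. Choose $J$ and $i$ as in
Proposition \ref{inequalities}. From
$i(q+i)+e(J)\leq\mu(J)\leq i(q+j)$ we get $i\leq j$. On the other hand,
$$
i(r-i)\geq\mu(J^c)\geq j(r+q)-i(q+j)=j(r-i)+q(j-i),
$$
so $i=j$. Hence $e(J)=0$, and $\mu_a=q+j$ for all $a\in J$.

Each fiber of $\Fl\ra\Fl_{r-j}$ is a flag bundle over a Grassmannian
$\Gr(j,q+j)$, and $\shL^\mu$ restricts to the pullback of the dualizing sheaf
of this Grassmannian. Its cohomology sits in degree $jq$. Now use base change
and the Leray spectral sequence.
\qed

\section{The cohomology ring}
\label{ring}

We shall compute $H^*(Y,\O_Y)$ from the Koszul resolution
\begin{equation}
\label{koszul}
0\lra\Lambda^r\shE^\vee\lra\ldots\lra\shE^\vee\lra\O_G\lra\O_Y\lra 0.
\end{equation}
The next two statements involve only $G$ and $\shE$, and we allow $r=1$ in
them.

Fix $0\leq j\leq r$. Let $Z_j$ be the variety of pairs $S'\subset S\subset V$
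of subspaces of dimensions $r-j$ and $r$, and set $\shR=\shS/\shS'$. The
projection $g:Z_j\ra\Gr(r-j,V)$ is a Grassmann bundle of relative dimension
$jq$, with relative cotangent bundle $\shR\otimes\shQ^\vee$. The surjection
$\shS\ra\shR$ thus induces a surjection
\begin{equation}
\label{surjection}
\Lambda^j\shE^\vee=F^*(\Lambda^j\shS)\otimes(\det\shS)^{\otimes j}\lra
(\det\shR)^{\otimes q}\otimes(\det\shS)^{\otimes j}=\omega_g
\end{equation}
onto the relative dualizing sheaf. Here it is essential that the rank of $\shQ$
equals the exponent of Frobenius.

\begin{proposition}
\label{terms}
The map (\ref{surjection}) is bijective on cohomology. The group
$H^t(G,\Lambda^j\shE^\vee)$ is 1-dimensional for $t=jq$, and zero otherwise.
\end{proposition}

\proof
On $\Fl$, the bundle $\Lambda^j\shE^\vee$ has a filtration whose quotients are
the $\shL^\mu$ with $\mu=j\one+q\one_I$, one for each subset $I$ with $j$
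elements. The quotient $\omega_g$ corresponds to the set of the last $j$
indices. All other quotients are acyclic by Corollary \ref{extremal}, so the
kernel of (\ref{surjection}) is acyclic. Relative duality gives
$Rg_*\omega_g=\O[-jq]$, and the structure sheaf of a Grassmannian has no higher
cohomology.
\qed

\medskip
Cup product and exterior product turn
$A_r=\bigoplus_{j=0}^rH^{jq}(G,\Lambda^j\shE^\vee)$ into an algebra.
Let $\xi\in H^q(G,\shE^\vee)$ be a generator.

\begin{lemma}
\label{power}
We have $\xi^r\neq 0$ in $A_r$.
\end{lemma}

\proof
We use induction on $r$, the case $r=1$ being clear. Let $r\geq 2$, and choose
subspaces $L\subset S'\subset V$ of dimensions $1$ and $r-1$. They define
subvarieties
$$
P=\Gr(1,V/S')\quad\subset\quad G'=\Gr(r-1,V/L)\quad\subset\quad G.
$$
Let $\shE'$ be the analog of $\shE$ on $G'$. The map $\shS\ra\shS/L$ on $G'$
induces a map $\shE^\vee|_{G'}\ra\shE'^\vee$, hence a homomorphism of algebras
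$A_r\ra A_{r-1}$. Restricting further to $P\simeq\PP^q$ in the same way, we get
$$
H^q(G,\shE^\vee)\lra H^q(G',\shE'^\vee)\lra H^q(P,\O_P(-q-1)).
$$
The composition is the map (\ref{surjection}) for $j=1$, followed by
restriction to the fiber $P$ of $g$. It is bijective by Proposition
\ref{terms} and base change. So $\xi$ maps to a generator of
$H^q(G',\shE'^\vee)$, and $\xi^{r-1}\neq 0$ by the induction hypothesis.

Since $\Lambda^r\shE^\vee=\omega_G$, the multiplication
$$
H^q(G,\shE^\vee)\times H^{(r-1)q}(G,\Lambda^{r-1}\shE^\vee)\lra
H^{rq}(G,\omega_G)
$$
is the perfect pairing of Serre duality. Both factors are 1-dimensional, whence
$\xi^r\neq 0$.
\qed

\medskip
This gives our first main result:

\begin{theorem}
\label{cohomology}
We have $H^*(Y,\O_Y)=k[x]/(x^{r+1})$, where $x$ has degree $m=q-1$.
\end{theorem}

\proof
The Koszul complex is a sheaf of differential graded algebras, so
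(\ref{koszul}) yields a multiplicative spectral sequence
$$
E_1^{-j,t}=H^t(G,\Lambda^j\shE^\vee)\Longrightarrow H^{t-j}(Y,\O_Y).
$$
Up to signs, its first page is the algebra $A_r$. It has one 1-dimensional term
in each of the total degrees $0,m,\ldots,rm$, and no others. Since $m\geq 2$,
all differentials vanish. Let $x\in H^m(Y,\O_Y)$ be the class corresponding to
$\xi$. Then $x^r\neq 0$ by Lemma \ref{power}, so $1,x,\ldots,x^r$ form a basis.
\qed

\medskip
The smallest example is a fourfold in $\Gr(2,5)$ in characteristic three.
Schubert calculus gives $c_2^2=790$ and $c_4=210$. So Riemann--Roch yields
$\chi(\O_Y)=(3c_2^2-c_4)/720=3$, in agreement with the theorem.

\begin{remark}
\label{cheng}
The same method applies to Cheng's varieties \cite{Cheng}. Let
$Y'\subset\Gr(r,r+qr)$ be the Fano scheme of $(r-1)$-planes on the Fermat
hypersurface of degree $q+1$. It is the zero scheme of a transversal section of
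the dual of $\shS\otimes F^*\shS$. The weights in its Koszul complex are
$\mu=\sum_{(a,b)\in T}(\one_a+q\one_b)$ with $T\subset\{1,\ldots,r\}^2$.
If $\shL^\mu$ is not acyclic, then Proposition \ref{inequalities}, with $qr$
in place of $q$, gives
$$
\mu(J)-q\mu(J^c)\geq(q+1)(i^2+e(J)).
$$
A pair $(a,b)$ contributes $q+1$ to the left hand side if it lies in
$J\times J$, zero if it lies in $J^c\times J$, and a negative number otherwise.
Together with $\mu(J)\geq i(qr+i)$, this forces $e(J)=0$ and
$T=\{1,\ldots,r\}\times J$. Then $\shL^\mu$ is again a relative dualizing
sheaf, with cohomology in degree $iqr$. Hence $H^t(Y',\O_{Y'})$ is
1-dimensional for $t=ir(q-1)$, $0\leq i\leq r$, and zero otherwise.
\end{remark}

\section{Nonliftability}

As in \cite{Schroeer}, a \emph{formal lifting to characteristic zero} is a
proper flat formal scheme $\mathfrak{Y}\ra\Spf(R)$ with closed fiber $Y$, where
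$R$ is a complete local noetherian ring with residue field $k$ in which $p$ is
not nilpotent. We write $W=W(k)$ for the ring of Witt vectors.

\begin{theorem}
\label{no lifting}
The variety $Y$ has no formal lifting to characteristic zero.
\end{theorem}

\proof
Assume that $\mathfrak{Y}$ is such a lifting. Dividing $R$ by a suitable prime
ideal and normalizing, we reduce to the case that $R$ is a discrete valuation
ring finite over $W$. Let $K$ be its field of fractions. By Theorem
\ref{cohomology}, no two consecutive groups $H^t(Y,\O_Y)$ are nonzero. Hence
$H^t(\mathfrak{Y},\O_{\mathfrak{Y}})$ is free of rank $h^t(\O_Y)$ for all $t$.

First suppose $q=3$. By Proposition \ref{lefschetz} and \cite{KM}, the group
$H^2_{\rm crys}(Y/W)[1/p]$ is 1-dimensional. It is spanned by $h$, so it has
slope one. Let $Z$ be the rigid generic fiber of $\mathfrak{Y}$. The
crystalline comparison theorem for smooth proper formal schemes
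(\cite{BMS}, Theorem 1.1) shows that this isocrystal, together with the Hodge
filtration on $H^2_{\rm dR}(Z/K)$, comes from a crystalline representation. It
is therefore weakly admissible, and the only jump of the filtration is in
degree one. The Hodge--de Rham spectral sequence of $Z$ degenerates
(\cite{Scholze}, Corollary 1.8), so $H^2(Z,\O_Z)=0$. But this group is
1-dimensional, contradiction.

Now suppose $q\geq 4$. Then $H^1(Y,\O_Y)=H^2(Y,\O_Y)=0$, so every line bundle
lifts uniquely. Hence $\mathfrak{Y}$ is the completion of a smooth projective
$R$-scheme with trivial relative dualizing sheaf. By the Lefschetz principle,
we may regard its geometric generic fiber as a complex projective manifold
$Z$. It has the same Betti numbers and the same numbers $h^t(\O)$ as $Y$.

If $q$ is even, we can argue as Hirokado \cite{Hirokado} did. The number $m$ is
odd and less than $d$, so $b_m(Z)=0$ by Proposition \ref{lefschetz}. This
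contradicts $h^m(\O_Z)=1$.

If $q$ is odd, then $\chi(\O_Z)=r+1$ is nonzero. So the Beauville--Bogomolov
decomposition \cite{Beauville} of $Z$ has no torus factor. Thus $\pi_1(Z)$ is
finite, and the universal cover is a product of $u\geq 1$ irreducible factors
of even dimension, which $\pi_1(Z)$ permutes. Distinct orbits give linearly
independent classes in $H^2(Z,\QQ)$. Since $b_2(Z)=1$, the action is
transitive, and all factors are isomorphic. They are not hyperk\"ahler, because
$c_3(Z)\neq 0$ by Proposition \ref{chern}. So they are Calabi--Yau, and
$$
|\pi_1(Z)|\cdot(r+1)=2^u.
$$
Hence $\pi_1(Z)$ has order prime to $p$. By Proposition \ref{fundamental} and
the specialization theorem (\cite{SGA1}, Expos\'e X, Corollary 3.9), it is
trivial. Then $u=1$ and $r=1$, contradiction.
\qed

\section{The versal deformation}
\label{deformations}

In this section we assume $q\geq 4$. Let $D_Y$ be the deformation functor of
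$Y$ on local Artin $W$-algebras with residue field $k$. Our second main result
describes its hull.

\begin{theorem}
\label{versal}
The hull of $D_Y$ is a power series ring $k[[t_1,\ldots,t_N]]$, where
$N\geq n\binom{n}{r}-n^2>0$. In particular, $Y$ does not lift to $W_2=W/p^2W$.
\end{theorem}

We need some vanishing results in low degrees. Let $A=\Hom(k^r,V)$, viewed as
an affine space, and let $A^\circ\subset A$ be the open set of injective maps.
It is a $\GL_r$-torsor over $G$, so each representation $M$ of $\GL_r$ defines
a bundle $M(\shS)$. The complement of $A^\circ$ has codimension $q+1$. Hence
$H^0(A^\circ,\O)=k[A]=\Sym(k^r\otimes V^\vee)$, and $H^t(A^\circ,\O)=0$ for
$0<t<q$. Descent gives
\begin{equation}
\label{descent}
H^t(G,M(\shS))=H^t(\GL_r,M\otimes k[A])\qquad\text{for } t<q.
\end{equation}
If the center of $\GL_r$ acts on $M$ with positive weight, these groups vanish.
If it acts trivially, they equal $H^t(\GL_r,M)$.

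\begin{lemma}
\label{normal}
Let $\shI\subset\O_G$ be the ideal of $Y$. The map
$H^t(G,\shE\otimes\shE^\vee)\ra H^t(G,\shE\otimes\shI)$ is bijective for
$t\leq 2$. The map $H^0(G,\shE)\ra H^0(Y,\shE|_Y)$ is surjective, with kernel
$ks$.
\end{lemma}

\proof
Let $j\geq 2$. On $\Fl$, the bundle $\shE\otimes\Lambda^j\shE^\vee$ is filtered
by line bundles $\shL^\mu$ with $\mu=(j-1)\one+q\one_I-q\one_a$ and $|I|=j$.
By Corollary \ref{extremal}, applied with $j-1$, it has no cohomology in
degrees less than $(j-1)q$. This includes all degrees $\leq j+1$. The Koszul
complex then shows that the kernel of
$\shE\otimes\shE^\vee\ra\shE\otimes\shI$ has no cohomology in degrees
$\leq 3$, which gives the first assertion.

The $q$-th power Frobenius twist of $k^r$ is a simple $\GL_r$-module. It has
only scalar endomorphisms and no self-extensions (\cite{Jantzen}, II.2.12). So
(\ref{descent}) gives $H^0(G,\shE\otimes\shE^\vee)=k$ and
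$H^1(G,\shE\otimes\shE^\vee)=0$, and the second assertion follows.
\qed

\begin{lemma}
\label{tangent}
We have $H^1(Y,\Theta_G|_Y)=0$ and $h^0(\Theta_G|_Y)\leq n^2-1$.
\end{lemma}

\proof
According to Demazure \cite{Demazure}, $H^1(G,\Theta_G)=0$ and
$h^0(\Theta_G)=n^2-1$. In view of (\ref{koszul}), it suffices to check that
$H^t(G,\Theta_G\otimes\Lambda^j\shE^\vee)=0$ for $j\geq 1$ and $t\leq j+1$.
For $j=1$, tensor the exact sequence
$0\ra\shS^\vee\otimes\shS\ra\shS^\vee\otimes V\ra\Theta_G\ra 0$ with
$\shE^\vee$. The first two terms then have positive central weight, so by
(\ref{descent}) they have no cohomology in degrees $\leq 3$. This settles
$j=1$.

Let $j\geq 2$. On $\Fl$, our bundle is filtered by the bundles
$\shL^\mu\otimes\shQ$ with $\mu=j\one+q\one_I-\one_a$ and $|I|=j$. We show that
these have no cohomology in degrees less than $(j-1)q$. We may assume that
$\shL^\mu\otimes\shQ$ is not acyclic. Since $\shQ=V/\shS$, either $\shL^\mu$ or
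some $\shL^{\mu+\one_b}$ is not acyclic. In both cases Proposition
\ref{inequalities} gives a set $J$ with
$$
i(j-i)+1\geq q|J\smallsetminus I|+e(J)\quad\text{and}\quad
(r-i)(i-j)+1\geq q|I\smallsetminus J|+e(J).
$$
The first inequality excludes $i>j$, and the second excludes $i<j$. Hence
$I=J$ and $e(I)\leq 1$. It follows that $I$ contains the last $j-1$ indices.

A fiber of $\Fl\ra\Fl_{r-j+1}$ is the flag bundle of the tautological bundle
$\shS'$ on $G'=\Gr(j-1,V')$, where $\dim V'=q+j-1$. On this fiber, $\shL^\mu$ is
$\omega_{G'}(-1)$, tensored with $\shL_a^\vee$ if $a$ is among the last $j-1$
indices. The derived direct image of $\shL_a^\vee$ on $G'$ is $\shS'^\vee$ if
$a$ is the first of these indices, and zero for the others. So the derived
direct image of $\shL^\mu\otimes\shQ$ on $G'$ is zero, or else Serre dual to
one of the bundles
$$
\shQ^\vee(1)\qquad\text{and}\qquad\shS'\otimes\shQ^\vee(1).
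$$
On the variety of complete flags in $V'$, these two bundles are filtered by
line bundles $\shL^\nu$ with all $\nu_c\in\{-1,0\}$. If $\nu$ is nondecreasing,
then $\shL^\nu$ is globally generated, and has no higher cohomology by Kempf's
Vanishing Theorem (\cite{Jantzen}, II.4.5). Otherwise it has degree $-1$ on the
fibers of a $\PP^1$-bundle, and is acyclic. Thus the cohomology of
$\shL^\mu\otimes\shQ$ on our fibers is concentrated in degree
$\dim G'=(j-1)q$, and the Leray spectral sequence finishes the proof.
\qed

\medskip
The obstruction over the Witt vectors comes from the next lemma. That Frobenius
twists of homogeneous bundles lead to nonliftable varieties is a familiar idea;
compare Lauritzen and Rao \cite{LR}.

\begin{lemma}
\label{bundle}
The bundle $\shE$ does not lift to the Grassmannian $G_2$ over $W_2$.
\end{lemma}

\proof
Otherwise $F^*\shS$ lifts as well. Pull the lifting back to the $\GL_r$-torsor
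$A_2^\circ\ra G_2$. Its reduction modulo $p$ is a free sheaf on $A^\circ$, and
a basis lifts because $H^1(A^\circ,\O)=0$. So its global sections form a free
$W_2[A]$-module with a compatible action of $\GL_r$. The fiber at the origin
is a representation of the group scheme $\GL_r$ over $W_2$ that lifts the
$q$-th power Frobenius twist of $k^r$.

This representation has a basis $v_1,\ldots,v_r$, where $v_a$ has weight
$q\one_a$ for the diagonal torus. For weight reasons, the elementary matrix
$1+tE_{12}$ fixes $v_1$ and sends $v_2$ to $v_2+ct^qv_1$ for some $c\in W_2$.
Reducing modulo $p$, we see that $c$ is a unit. Hence $(t+t')^q=t^q+t'^q$ in
$W_2[t,t']$. This is false, because $\binom{q}{q/p}$ is not divisible by $p^2$.
\qed

\begin{proof}[Proof of Theorem \ref{versal}]
We first show that $Y$ does not lift to a $W_2$-flat subscheme of $G_2$.
Suppose it does. The ideal $\shI_2$ of the lifting is then a flat lifting of
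$\shI$, and $p\shI_2\simeq\shI$. On a trivializing affine open covering, choose
liftings of $\shE^\vee$, liftings $g_{\alpha\beta}$ of its transition maps, and
liftings $\varphi_\alpha$ of $\varphi:\shE^\vee\ra\shI$ with values in
$\shI_2$. Write
$$
g_{\alpha\beta}g_{\beta\gamma}-g_{\alpha\gamma}=p\,o_{\alpha\beta\gamma}
\qquad\text{and}\qquad
\varphi_\alpha g_{\alpha\beta}-\varphi_\beta=p\,\psi_{\alpha\beta}.
$$
The class of $o$ in $H^2(G,\shE\otimes\shE^\vee)$ is the obstruction to lifting
$\shE^\vee$, and $\varphi\circ o$ is the coboundary of $\psi$. By Lemma
\ref{normal} the obstruction vanishes, contradicting Lemma \ref{bundle}.

Now let $H$ be the complete local ring at $[Y]$ of the Hilbert scheme of the
Grassmannian over $W$. The normal bundle of $Y$ is $\shE|_Y$, so
$H=W[[t_1,\ldots,t_u]]/\mathfrak{a}$ with $u=h^0(\shE|_Y)$. By Lemma
\ref{normal}, there are sections $s_1,\ldots,s_u$ of $\shE$ that restrict to a
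basis of $H^0(Y,\shE|_Y)$. The zero scheme of $s+\sum y_is_i$ defines a map
$H/pH\ra k[[y_1,\ldots,y_u]]$ that is bijective on cotangent spaces. It is
therefore surjective, and for dimension reasons $H/pH=k[[t_1,\ldots,t_u]]$.
Thus $\mathfrak{a}=p\mathfrak{b}$ for some ideal $\mathfrak{b}$. If
$\mathfrak{b}$ were a proper ideal, then $t_i\mapsto 0$ would define a map
$H\ra W_2$, which we have just excluded. So $H=k[[t_1,\ldots,t_u]]$.

Since $H^1(Y,\Theta_G|_Y)=0$, the forgetful map $\Spf(H)\ra D_Y$ is formally
smooth. Hence $H$ is a power series ring over the hull of $D_Y$. So the hull is
regular and annihilated by $p$, that is, a power series ring over $k$. By the
normal bundle sequence and Lemmas \ref{normal} and \ref{tangent}, its dimension
is
$$
N=h^1(\Theta_Y)\geq h^0(\shE|_Y)-h^0(\Theta_G|_Y)\geq h^0(\shE)-n^2.
$$
Finally, consider the exact sequence
$0\ra F^*(\shQ^\vee)(1)\ra\O_G(1)^{\oplus n}\ra\shE\ra 0$.
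The bundle on the left comes from a nontrivial simple representation of
$\GL_q$ with trivial central character. By the analog of (\ref{descent}) for
$\shQ$, in degree zero, it has no sections. Hence
$h^0(\shE)\geq n\binom{n}{r}$, and this exceeds $n^2$ because
$2\leq r\leq n-2$.
\end{proof}

\section{The Artin--Mazur formal groups}

We return to arbitrary $q\geq 3$. For $1\leq j\leq r$ we have
$H^{jm-1}(Y,\O_Y)=H^{jm+1}(Y,\O_Y)=0$. According to Artin and Mazur \cite{AM},
the functor $\Phi_Y^{jm}$ is therefore a smooth 1-dimensional formal group,
with Cartier module $H^{jm}(Y,W\O_Y)$.

\begin{proposition}
The formal groups $\Phi_Y^m,\Phi_Y^{2m},\ldots,\Phi_Y^{rm}$ are all isomorphic
to $\hat{\GG}_a$.
\end{proposition}

\proof
For $\Phi^m_Y$ we adapt the slope argument in \cite{Schroeer}, Section 8. By
\cite{KM}, the isocrystal $H^m_{\rm crys}(Y/W)[1/p]$ has dimension $b_m(Y)$,
which equals $b_m(G)$. If $m$ is odd, it vanishes. If $m$ is even, the Schubert
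classes $\alpha_i$ of codimension $m/2$ form a basis of $H^m(Y,\QQ_l)$. The
Hard Lefschetz Theorem shows that the matrix of intersection numbers
$(\alpha_i\alpha_{i'}h^{d-m})$ on $Y$ is invertible. So the crystalline classes
of the $\alpha_i$ also form a basis, and the only slope is $m/2\geq 1$. In both
cases there is no slope less than one. Hence $\Phi^m_Y$ has infinite height,
and is isomorphic to $\hat{\GG}_a$.

Consequently Frobenius annihilates $H^m(Y,W\O_Y)$. Choose an element
$\tilde{x}$ of this module that maps to $x$. Then $\tilde{x}^j$ is annihilated
by Frobenius, hence by $p$. By Theorem \ref{cohomology} it maps to a generator
of $H^{jm}(Y,\O_Y)$, so it generates the Cartier module of $\Phi^{jm}_Y$. Thus
$p$ annihilates $\Phi^{jm}_Y$, and this formal group is additive as well.
\qed

\medskip
So our varieties have infinite height, as do the threefolds in
\cite{Schroeer}. It would be interesting to know which degrees $m$, besides
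$2$ and the numbers $q-1$, occur for simply connected varieties with trivial
canonical class and a $\PP^r[m]$-unit, $r\geq 2$.

\begin{thebibliography}{99}

\bibitem{AZ}
P.~Achinger, M.~Zdanowicz:
Non-liftable Calabi--Yau varieties in characteristic $p\geq 5$.
arXiv:1710.08202.

\bibitem{AM}
M.~Artin, B.~Mazur:
Formal groups arising from algebraic varieties.
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 10 (1977), 87--131.

\bibitem{Beauville}
A.~Beauville:
Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle.
J.\ Differential Geom.\ 18 (1983), 755--782.

\bibitem{BMS}
B.~Bhatt, M.~Morrow, P.~Scholze:
Integral $p$-adic Hodge theory.
Publ.\ Math.\ IH\'ES 128 (2018), 219--397.

\bibitem{BCCO}
D.~Burek, T.~Chmiel, S.~Cynk, M.~Oczko:
A projective Calabi--Yau threefold in characteristic 5 non-liftable to
characteristic 0.
arXiv:2611.15943.

\bibitem{Cheng}
R.~Cheng:
$q$-bic hypersurfaces and their Fano schemes.
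arXiv:2307.06160.

\bibitem{Debarre}
O.~Debarre:
Th\'eor\`emes de connexit\'e pour les produits d'espaces projectifs et les
grassmanniennes.
Amer.\ J.\ Math.\ 118 (1996), 1347--1367.

\bibitem{Demazure}
M.~Demazure:
Automorphismes et d\'eformations des vari\'et\'es de Borel.
Invent.\ Math.\ 39 (1977), 179--186.

\bibitem{GK}
G.~van der Geer, T.~Katsura:
On the height of Calabi--Yau varieties in positive characteristic.
Doc.\ Math.\ 8 (2003), 97--113.

\bibitem{SGA1}
A.~Grothendieck:
Rev\^etements \'etales et groupe fondamental.
Lecture Notes in Math.\ 224, Springer, 1971.

\bibitem{Hirokado}
M.~Hirokado:
A non-liftable Calabi--Yau threefold in characteristic 3.
Tohoku Math.\ J.\ 51 (1999), 479--487.

\bibitem{Jantzen}
J.~Jantzen:
Representations of algebraic groups. Second edition.
Amer.\ Math.\ Soc., 2003.

\bibitem{KM}
N.~Katz, W.~Messing:
Some consequences of the Riemann hypothesis for varieties over finite fields.
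Invent.\ Math.\ 23 (1974), 73--77.

\bibitem{Krug}
A.~Krug:
Varieties with $\PP$-units.
Trans.\ Amer.\ Math.\ Soc.\ 370 (2018), 7959--7983.

\bibitem{LR}
N.~Lauritzen, A.~Rao:
Elementary counterexamples to Kodaira vanishing in prime characteristic.
Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.\ 107 (1997), 21--25.

\bibitem{Lazarsfeld}
R.~Lazarsfeld:
Positivity in algebraic geometry II.
Springer, 2004.

\bibitem{PZ}
Zs.~Patakfalvi, M.~Zdanowicz:
On the Beauville--Bogomolov decomposition in characteristic $p\geq 0$.
arXiv:1912.12742.

\bibitem{RS}
D.~R\"ossler, S.~Schr\"oer:
Moret-Bailly families and non-liftable schemes.
arXiv:2006.16775.

\bibitem{Scholze}
P.~Scholze:
$p$-adic Hodge theory for rigid-analytic varieties.
Forum Math.\ Pi 1 (2013), e1.

\bibitem{Schroeer}
S.~Schr\"oer:
Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors.
Compos.\ Math.\ 140 (2004), 1579--1592.

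\bibitem{Srivastava}
T.~K.~Srivastava:
Pathologies of Hilbert scheme of points of supersingular Enriques surface.
arXiv:2010.08976.

\end{thebibliography}

\end{document}
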